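\documentclass[10pt,twoside]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\bight}{bight}
\DeclareMathOperator{\ara}{ara}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\hpd}{hpd}
\DeclareMathOperator{\hdepth}{hdepth}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\A}{\mathbb A}
\newcommand{\V}{\mathbb V}
\newcommand{\OO}{\mathcal O}
\newcommand{\sx}[1]{\langle #1\rangle}

\title[]{A linear bound for the arithmetical rank\\ of monomial ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a monomial ideal, in any number of variables over an algebraically closed field, has arithmetical rank at most $4p-3$, where $p$ is the largest projective dimension of its quotient ring over all characteristics. In characteristic zero, the connectivity of the links of the associated simplicial complex determines the arithmetical rank up to a factor of two.
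\end{abstract}

\maketitle

\section{Introduction}

Let $R=K[x_1,\dots,x_n]$, and let $I$ be a nonzero proper ideal of $R$ generated by squarefree monomials, for instance the edge ideal of a graph. Then $I$ is the Stanley--Reisner ideal of a simplicial complex $\Delta$. Its \textit{arithmetical rank}, $\ara I$, is the least number of polynomials that generate $I$ up to radical. By Lyubeznik \cite{L},
\[
\hgt I\le\bight I\le\pd R/I\le\ara I,
\]
where $\bight I$ is the largest height of a minimal prime of $I$. Much work has gone into reversing the last inequality. It is an equality for the edge ideals of forests \cite{KT} and of cyclic and bicyclic graphs \cite{BKMY}, and for the Cohen--Macaulay ideals of height two \cite{K2}. Barile and Macchia bounded $\ara I-\bight I$ by the number of cycles, first for graphs with pairwise disjoint cycles \cite{BM1} and then for cactus graphs \cite{BM2}. Equality fails in general: Yan \cite{Y} showed that Reisner's ideal has arithmetical rank $4$ over every field, although its projective dimension is $4$ only in characteristic $2$. The natural invariant to compare with $\ara I$ is therefore $p(I)$, the maximum of $\pd R/I$ over all ground fields. The known general upper bounds involve the number of variables \cite{G} or the length of a Lyubeznik resolution \cite{K1}. To our knowledge, the literature leaves open whether $\ara I$ is bounded by any function of $p(I)$.

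We will show that
\[
\ara I\le 4p(I)-3 .
\]
This follows from a finer statement. Hochster's formula expresses $p(I)$ through the homology of the links of $\Delta$. Replacing homology by homotopy gives an invariant $\hpd I$, which lies between $p(I)$ and $2p(I)-1$. Our main result, Theorem \ref{main}, is that
\[
\hpd I\le\ara I\le 2\hpd I-1 .
\]
The upper bound holds in every characteristic. The lower bound, in characteristic zero, is an easy consequence of a theorem of Hamm \cite{H}.

The proof has two halves. In the first (Sections 3 and 4) we add many new variables $z_1,\dots,z_e$ to $I$, and use null-homotopies in the links of $\Delta$ to construct $e+\hpd I$ equations for the enlarged ideal. In the second (Sections 5 and 6) we eliminate the new variables, losing a factor of two only once. Whether a new variable always raises the arithmetical rank by exactly one is Question 6.1 of \cite{BPW}. Both halves rest on Lemma \ref{key}, which removes an unwanted component of a zero set when that component can be pushed away along a cylinder. The lemma is inspired by the homotopy principle of Euler class theory (see \cite{BS}). The shape of the equations in Section 3 is borrowed from Barile and Terai \cite{BT}.

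Throughout, $K$ is algebraically closed.

\section{Preliminaries}

A simplicial complex contains the empty face, but need not have every variable as a vertex. A space is $(-1)$-connected if it is non-empty, and every space is $k$-connected for $k\le-2$.

\begin{defn}
The \textit{homotopical depth} $\hdepth\Delta$ is the largest $d$ such that $\lk\sigma$ is $(d-|\sigma|-2)$-connected for all $\sigma\in\Delta$. We set $\hpd I=n-\hdepth\Delta$.
\end{defn}

Note that $\hdepth\Delta\le\dim R/I$. Equality means that $\Delta$ is \textit{homotopy Cohen--Macaulay} in the sense of Quillen \cite{Q}.

\begin{lem}\label{compare}
We have $p(I)\le\hpd I\le2p(I)-1$. If $\operatorname{char}K=0$, then $\hpd I\le\ara I$.
\end{lem}

\begin{proof}
Let $p=p(I)$. By Hochster's formula (\cite{BH}, Section 5.3), $n-p$ is the largest $d$ such that $\widetilde H_i(\lk\sigma;\mathbb Z)=0$ for all $\sigma$ and all $i\le d-|\sigma|-2$. This gives the first inequality.

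For the second, by the Hurewicz theorem it suffices to show that $\lk\sigma$ is simply connected when $n-2p+1-|\sigma|\ge3$. Set $\delta=n-p-|\sigma|\ge p+2$. The faces of $\lk\sigma$ with at most $\delta$ vertices form a Cohen--Macaulay complex $\Gamma$ with the same fundamental group and at most $\delta+p\le2\delta-2$ vertices. Fix a facet $F$ of $\Gamma$ and a lifting of it to the universal cover. Every face with at least $\delta-1$ vertices meets $F$, so it has a unique lifting that meets the lifting of $F$. Two facets through a vertex $v$ are joined by a chain of facets through $v$ in which consecutive terms share $\delta-1$ vertices. Hence the liftings fit together to a section of the universal cover, and $\Gamma$ is simply connected.

For the last claim we may assume that $K=\mathbb C$. Let $r=\ara I$. Setting $x_i=1$ for $i\in\sigma$, we obtain $r$ equations for the subspace arrangement of $\lk\sigma$ in $\mathbb C^{n-|\sigma|}$. By \cite{H}, if an analytic germ in $\mathbb C^N$ is defined by $r$ equations, then its intersection with a small sphere is $(N-r-2)$-connected. Here this intersection retracts, by $x_i\mapsto|x_i|$, onto a copy of $\lk\sigma$. Thus $\hdepth\Delta\ge n-r$.
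\end{proof}

We write $\V(f)$ for the zero locus of a sequence $f$, $D(h)$ for the complement of $\V(h)$, and $I(V)$ for the ideal of a closed set $V$. We also set $\ara V=\ara I(V)$ and $x^A=\prod_{i\in A}x_i$.

\begin{defn}
A \textit{tame transformation} of a finite sequence of functions is a composition of the following operations: applying a constant invertible matrix, adding to an entry a multiple of another entry, and replacing an entry by a positive power of it.
\end{defn}

Tame transformations preserve the zero set, and they can be lifted from a closed subvariety to the ambient affine variety.

\begin{rem}\label{bertini}
Let $f_1,\dots,f_r,h$ be functions on an open subset of $\A^n$. After adding to each $f_i$ the product of $h$ and a general polynomial of degree at most one, the scheme $\V(f)\cap D(h)$ is empty or smooth of pure dimension $n-r$. Indeed, vanishing with dependent differentials at a given point of $D(h)$ imposes at least $n+1$ conditions.
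\end{rem}

In applying the next two lemmas, we use that a finite, injective and unramified morphism of schemes of finite type over $K$ is a closed embedding.

\begin{lem}\label{embed}
Let $Y$ be an affine scheme of finite type with $\dim Y\le d+1$, and let $Y_0$ be a closed subscheme. Let $P_1,\dots,P_k$ be smooth locally closed subschemes of $Y$. Let $M$ be an affine variety, $e\ge2d+3$, and $V\subset M\times\A^e$ a closed set of dimension at most $d$. Suppose that $a\colon Y\to M\times\A^e$ is finite on $Y_0$ and unramified on each scheme $P_j\cap Y_0$. Then there is a finite morphism $\varphi\colon Y\to M\times\A^e$ that agrees with $a$ on $Y_0$, is unramified on each $P_j$, and maps $Y\setminus Y_0$ injectively into the complement of $V$.
\end{lem}

\begin{proof}
Embed $M$ in an affine space. Let $J$ be the ideal of $Y_0$, and choose algebra generators $c_i$ of $\OO(Y)$. Let $b$ be the list formed by generators of $J$, their products with the $c_i$, and, for each $i$, an element of $J$ that is a monic polynomial in $c_i$ over $K[a]$. Then $(a,b)$ is finite, embeds $Y\setminus Y_0$, and is unramified on each $P_j$. Put $\varphi=a+(0,Lb)$ for a general constant matrix $L$.

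It suffices that the linear map $(\alpha,\beta)\mapsto\alpha+(0,L\beta)$ kill none of the following nonzero vectors: the directions at infinity of $(a,b)(Y)$; the images of nonzero tangent vectors of the $P_j$; the differences between the images of two distinct points of $Y\setminus Y_0$; and the differences between the image of such a point and a point of $V\times0$. These form families of dimension at most $2d+2$. The matrices killing a given nonzero vector form a set that is empty or has codimension $e$, so a general $L$ works.
\end{proof}

\begin{lem}\label{conductor}
Let $\varphi\colon Y\to X$ be a finite morphism of affine schemes of finite type, $V\subset X$ a closed set, and $\varphi^{-1}(V)=\V(\mu)$. If $D(\mu)\to X\setminus V$ is a closed embedding, then $\mu^j\OO(Y)\subset\varphi^*(I(V))$ for all large $j$.
\end{lem}

\begin{proof}
The cokernel of $\varphi^*$ is a finite module supported on $V$, so some $I(V)^a$ kills it. Hence $I(V)^{a+1}\OO(Y)\subset\varphi^*(I(V))$. The left-hand side is an ideal that contains a power of $\mu$.
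\end{proof}

\section{Adding and removing components}

This section contains the algebraic tools. None of them is specific to monomial ideals.

\begin{lem}\label{key}
Let $X=\Spec A$ be an affine open subset of $\A^n$. Let $f=(f_1,\dots,f_r)\in A^r$, $h\in A$ and $V=\V(f,h)$. Suppose that the scheme $Z=\V(f)\cap D(h)$ is smooth of pure dimension $n-r\le r-3$. Suppose that the inclusion of $Z$ extends to a closed embedding $W\to D(h)$, where $W$ is an open neighbourhood of $Z=Z\times0$ in $Z\times\A^1$, and that the closure $\overline W$ of $W$ in $X$ lies in $W\cup V$. Then a tame transformation that never changes the last entry takes $(f,h)$ to a sequence $(f',h)$ with $\V(f')=V$.
\end{lem}

\begin{proof}
Set $k=r-1$ and $S=A[1/h]$. Let $\mathfrak w\subset S$ be the ideal of $W$, and let $t$ be the coordinate of $\A^1$.

\smallskip\noindent{\bf Step 1.} \textit{We make one equation transversal to $W$.} On $W$ we have $f=tu$, where $u$ vanishes nowhere. Since $\dim W\le r-2$, after a general linear change of $f$ the functions $u_1,\dots,u_k$ have no common zero on $W$, and $u_2,\dots,u_k$ have none on $Z$. Write $\sum_{i\le k}c_iu_i=1$ on $W$. By adding Koszul relations we may assume that $c_1=1$ on $Z$. Clearing denominators, we obtain $c_i\in A$ such that $\sum_{i\le k}c_if_i=h^at$ on $W$ and $c_1$ has no zero on $Z$.

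The function $f_r$ vanishes on $\overline W\cap\V(f_1,\dots,f_k)$. Hence some $f_r^N-\sum_{i\le k}a_if_i$, with $N\geq1$, vanishes on $W$. Replace $f_r$ by
\[
v=f_r\Big(f_r^N-\sum_{i\le k}a_if_i\Big)+\sum_{i\le k}c_if_i .
\]
Then $v=h^at$ on $W$, and $dv,df_2,\dots,df_k$ are linearly independent along $Z$.

\smallskip\noindent{\bf Step 2.} \textit{We make the other equations vanish on $W$.} The normal bundle of $Z$ is trivial, so the tangent bundles of $Z$ and $W$ are stably trivial. Thus $\mathfrak w/\mathfrak w^2$ is stably free of rank $k>\dim W$, and so it is free by Bass's cancellation theorem \cite{Ba}. Its restriction to $Z$ is $(\mathfrak w,v)/(\mathfrak w^2,v)$. There $f_2,\dots,f_k$ are everywhere independent. They can be completed to a basis, because the quotient line bundle is the determinant, which is trivial. Since $W$ retracts onto $Z$, every basis over $Z$ extends to $W$. We get a basis $y_1,\dots,y_k$ of $\mathfrak w/\mathfrak w^2$ with $y_i\equiv f_i$ modulo $(\mathfrak w^2,v)$ for $i\ge2$.

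For large $N$ we have $f_i^N\in vA+I(\overline W)^2$ for all $i\le k$. So, for large $b$, there are $E_1,\dots,E_k\in A$ such that
\begin{align*}
E_i&\equiv f_i^N+h^bf_{i+1}\pmod{vA},& E_i&\equiv h^by_{i+1}\pmod{\mathfrak w^2}\qquad(i<k),\\
E_k&\equiv f_k^N\pmod{vA},& E_k&\equiv h^bvy_1\pmod{\mathfrak w^2}.
\end{align*}
The sequence $(E,v,h)$ is a tame transform of $(f,h)$, and $\V(E,v)=V\cup Z$.

\smallskip\noindent{\bf Step 3.} \textit{We isolate $W$.} The scheme $\Sigma=\Spec S/(E_1,\dots,E_{k-1})$ is smooth along $W$, and $y=y_1$ is a local equation of $W$ in it. Near $W$ we have $E_k=y\phi$ on $\Sigma$, where $\phi=h^{a+b}t$ on $W$. Let $\mathfrak q=((E)S:\mathfrak w)$ and $Z'=\Spec S/\mathfrak q$, so that $\V(E)\cap D(h)=W\cup Z'$. Near $W$, the scheme $Z'$ is the divisor $\phi=0$ of $\Sigma$. It is therefore smooth along $Z=Z'\cap W$, and $y$ is a local equation of $Z$ in $Z'$.

On $Z'$ the function $v$ vanishes exactly along $Z$. Hence $v=\delta y^\nu$ on $Z'$ near $Z$, where $\delta$ is a unit and $\nu\ge1$ is locally constant. Pull back $\nu$ and $\delta|_Z$ to $W$ by the projection, and lift the latter to $\tilde\delta\in S$. Let $W'\subset\Sigma$ be the thickening $y^{\nu+1}=0$ of $W$. The functions $v$ on $Z'$ and $\tilde\delta y^\nu$ on $W'$ agree on the scheme $Z'\cap W'$, so they are restrictions of a single $g\in S$. Then $g\in\mathfrak w$, $v-g\in\mathfrak q$, and $\V(E,g)\cap D(h)=W$. Moreover, $g$ is a unit times $y^\nu$ on $\Sigma$ near $W$. Therefore
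\begin{equation}\label{split}
\V(E_1,\dots,E_{k-1},g)\cap D(h)=W\sqcup Q,
\end{equation}
where $Q$ is closed in $D(h)$ and $E_k$ has no zero on $Q$.

\smallskip\noindent{\bf Step 4.} \textit{We clear the denominator of $g$ and remove $W$.} Choose $c$ with $h^c(v-g)\in hA$. As $v$ vanishes on $\overline W\cap\V(h)$, there are $M$ and $q\in A$ with $v^{M-1}=h^cq$ on $W$. Put $G=v^M-h^c(v-g)q\in A$. Since $\mathfrak q\mathfrak w\subset(E)S$, we have
\[
G\equiv v^M-(v-g)v^{M-1}=v^{M-1}g\equiv g^M\pmod{(E)S}.
\]
Write $G=g^M+\sum s_iE_i$ with $s_i\in S$. Choose $\varepsilon\in S$ vanishing on $Q$ and nowhere on $W$. After multiplying it by a power of $h$, we have $\varepsilon,s_k\varepsilon\in hA$. Set
\[
f'=(E_1,\dots,E_{k-1},\,E_k+\varepsilon,\,G+s_k\varepsilon).
\]
Modulo $hA$ this is $(E,v^M)$. So $(f',h)$ is a tame transform of $(f,h)$, and $\V(f',h)=V$. Over $S$, the sequence $f'$ generates the ideal $(E_1,\dots,E_{k-1},g^M,E_k+\varepsilon)$, which is the unit ideal by \eqref{split}.
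\end{proof}

\begin{lem}\label{attach}
Let $V\subset\A^n$ be closed, $\ara V\le r$ and $h\in I(V)$. Let $W$ be a smooth closed subvariety of $D(h)$ with $\overline W\subset W\cup V$ and $\dim W\le r-2$. Suppose that its conormal bundle is free of rank at most $r-1$. Then $\ara(V\cup(W\cap\V(u)))\le r$ for all $u\in R$.
\end{lem}

\begin{proof}
Let $V=\V(f_1,\dots,f_r)$. After a general linear change, $f_1,\dots,f_{r-1}$ have no common zero on $W$. Then $f_r$ and $h$ vanish on $\overline W\cap\V(f_1,\dots,f_{r-1})$, so some $v=f_r^M-\sum_{i<r}a_if_i$ equals $h^M$ on $W$. Next, there are $N$ and $p_i\in R$ with $f_i^N-vp_i\in I(\overline W)^2$. Let $y_1,\dots,y_{r-1}\in I(\overline W)$ generate the conormal bundle, and set $E_i=f_i^N-vp_i+vy_i$ for $i<r$.

Then $\V(E,v)=V$. By Nakayama's lemma $W$ is open in $\V(E)$, so $Q=\V(E)\setminus W$ is closed. Both $v$ and $hu$ vanish on $Q\cap\overline W\subset V$. Hence, for large $s$, some $g\in R$ equals $v^s$ on $Q$ and $(hu)^s$ on $\overline W$. The zero set of $(E,g)$ is $V\cup(W\cap\V(u))$.
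\end{proof}

\begin{lem}\label{exchange}
Let $n\ge2d+3$ and $r=n-d$, and let $V\subset\A^n$ be closed of dimension at most $d$. Let $F=A\sqcup B$ have $d+1$ elements, with $A,B\neq\emptyset$, and denote the coordinates of $\A^F$ by $t_i$. Let $\varphi\colon\A^F\to\A^n$ be finite, with $\varphi^{-1}(V)=\V(t^A)$, and suppose that $D(t^A)\to\A^n\setminus V$ is a closed embedding. Set $V'=V\cup\varphi(\V(t^B))$. Then $\ara V\le r$ if and only if $\ara V'\le r$.
\end{lem}

\begin{proof}
By Lemma \ref{conductor} there are $h,u\in I(V)$ with $h\circ\varphi=(t^A)^j$ and $u\circ\varphi=(t^A)^jt^B$. The conormal bundle of $W=\varphi(D(t^A))$ is stably free of rank $r-1>d+1$, hence free. So the ``only if'' part follows from Lemma \ref{attach}.

Conversely, let $V'=\V(f_1,\dots,f_r)$. Choose $\xi\in R[1/h]^F$ such that $\xi\circ\varphi$ is the identity on $D(t^A)$. Let $\Gamma\subset\A^n\times\A^F$ be the graph of $\varphi$ over $\V(t^B)$. Choose generators $y_l(x,t)$ of its ideal which include, for each $i$, a monic polynomial in $t_i$ over $R$. The functions $y_l(x,\xi)$ vanish on $V'\cap D(h)$. So there is $N$ with $h^Ny_l(x,\xi)^N\in(f)R$ for all $l$.

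By Remark \ref{bertini} there is $\tilde f\equiv f$ modulo $h^{N+1}$ such that $Z=\V(\tilde f)\cap D(h)$ is smooth of pure dimension $d$. Note that $\V(\tilde f)=V\cup Z$, so we may assume that $Z\neq\emptyset$. Let $\widetilde Z\subset\A^n\times\A^F$ be the closure of the graph of $\xi|_Z$. On $\widetilde Z$, each $y_l^N$ equals an element of $hR$. Hence $\widetilde Z$ is finite over $\A^n$, and the reduced scheme $T=\widetilde Z\cap\V(h)$ lies in $\Gamma\cap\V(t^A)$.

Let $Y=\widetilde Z\times\A^1$ and $Y_0=(\widetilde Z\times0)\cup(T\times\A^1)$. Map $\widetilde Z\times0$ to $\A^n$ by the projection, and $T\times\A^1$ to $V$ by $(x,t,\tau)\mapsto\varphi(t+\tau\mathbf 1_B)$, where $\mathbf 1_B$ is the indicator vector of $B$. The second map is finite, because $t^B=0$ is a monic equation for $\tau$ over the coordinates of $t+\tau\mathbf 1_B$. The two maps agree on the scheme-theoretic intersection $T\times0$, so they define a finite map on $Y_0$.

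By Lemma \ref{embed}, applied to the closed set $V\cup Z$, this map extends to a finite map $\psi\colon Y\to\A^n$ such that $\psi^{-1}(V)=T\times\A^1$ and $Z\times\A^1\to\A^n\setminus V$ is a closed embedding. By Lemma \ref{conductor}, some $h'\in I(V)$ has no zero on $\psi(Z\times\A^1)$. Lemma \ref{key}, applied to $(\tilde f,h')$, gives $\ara V\le r$.
\end{proof}

\section{Ideals of large height}

We now connect a homotopy Cohen--Macaulay complex to a simplex by modifications of the kind in Lemma \ref{exchange}. Faces will have to be glued along non-injective maps, so we enlarge the class of complexes.

A \textit{generalized complex} is a contravariant functor $X$ from finite sets and injections to sets, such that $X(\emptyset)$ is a point and the permutations of $F$ act freely on $X(F)$. A simplicial complex is an example, with $X(F)$ the set of bijections from $F$ onto a face. The \textit{link} of $s\in X(B)$ is given by $(\lk s)(F)=\{x\in X(F\sqcup B):x|_B=s\}$. We denote by $\|X\|$ the semi-simplicial set whose set of $q$-simplices is $X(\{0,\dots,q\})$, and also its realization. Generalized complexes are finite, apart from $X^\infty$ and its links below.

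Let $\sx F$ be the simplex on $F$ and $\partial F$ its boundary. For $F=A\sqcup B$ with $A\ne\emptyset$, let $H(A,B)$ be the complex of the subsets of $F$ that do not contain $A$.

\begin{defn}
Fix $d$. Given any map $H(A,B)\to X$, the passage from $X$ to the pushout $X\cup_{H(A,B)}\sx F$ is a \textit{step} if $|F|=d$. The passage to $X\cup_{H(A,B)}\partial F$ is a \textit{move} if $|F|=d+1$. In both cases $(A,B)$ is its \textit{type}. We write $X\prec Y$ if $Y$ arises from $X$ by finitely many steps, and $X\nearrow Y$ if it arises by finitely many moves. We call $X$ \textit{good} if $\|\lk s\|$ is $(d-|B|-2)$-connected for all $B$ and all $s\in X(B)$.
\end{defn}

Both relations are preserved by pushouts along arbitrary maps. A move with $B=\emptyset$ changes nothing.

\begin{lem}\label{good}
A simplicial complex of homotopical depth at least $d$ is good. If $X\nearrow Y$, then $X\prec Y$. If $X\prec Y$ and $X$ is good, then so is $Y$.
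\end{lem}

\begin{proof}
If a simplicial complex $\Gamma$ has $\hdepth\Gamma\ge e$, then $\|\Gamma\|$ is $(e-2)$-connected (\cite{RW}, Proposition 2.14; see also \cite{HV}, Proposition 2.10). Applied to the links, this gives the first claim. A move adds the facets $F\setminus\{b\}$, $b\in B$, and adding them one at a time is a sequence of steps.

Now let $Y$ arise from $X$ by one step, let $s\in Y(T)$, and put $e=d-|T|$. If $s$ is new, its link is a simplex on $e$ vertices. Otherwise its link in $Y$ arises from its link in $X$ by attaching simplices on $e$ vertices along subcomplexes $H(A',B')$. These have homotopical depth $e$ and $e-1$, respectively. By the quoted result, $\|\lk s\|$ changes by attaching $(e-2)$-connected pairs, so it remains $(e-2)$-connected.
\end{proof}

\begin{lem}\label{fill}
If $X$ is good and $|A|+|B|\le d$, then every map $H(A,B)\to X$ extends to a map $\sx{A\sqcup B}\to X'$ for some $X'$ with $X\nearrow X'$.
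\end{lem}

\begin{proof}
Let $X^\infty$ be the union of a sequence of moves on $X$, chosen so that every map $H(A',B')\to X^\infty$ with $|A'|+|B'|=d+1$ extends to $\partial(A'\sqcup B')$. Then $X^\infty$ is good, and it suffices to prove that all maps $H(A,B)\to X^\infty$ with $|A|+|B|\le d$ extend to the simplex. We use induction on $j=|A|$ and, for fixed $j$, descending induction on $|B|$.

Let $\Lambda$ be the link of the image of $B$. We must extend a map $\partial A\to\Lambda$ to $\sx A$. We know that $\|\Lambda\|$ is $(j-2)$-connected, which settles the case $j=1$. For $j\ge2$, let $\Lambda'$ be the semi-simplicial set that agrees with $\|\Lambda\|$ up to dimension $j-1$ and has, in each higher dimension, exactly one simplex for every compatible boundary.

We claim that every horn in $\Lambda'$ can be filled. A horn on $q\le j+1$ vertices is a map $H(A',B\sqcup\{v\})\to X^\infty$ with $|A'|=q-1$. If $q\le j$, it is filled by the induction on $j$. If $q=j+1$, its missing face exists by the induction on $|B|$ when $j+|B|<d$, and by the construction of $X^\infty$ when $j+|B|=d$. If $q\ge j+2$, the missing face exists by the definition of $\Lambda'$. In the last two cases that definition also supplies the filler.

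A continuous map into a semi-simplicial set with this property, which is simplicial on a subcomplex, is homotopic relative to that subcomplex to a simplicial map (\cite{RS}, Theorem 5.3). Order $A$. Our map on $\partial A$ extends continuously to the simplex, because $\Lambda'$ is $(j-2)$-connected. Hence it extends to a $(j-1)$-simplex of $\Lambda'$, that is, of $\|\Lambda\|$.
\end{proof}

\begin{lem}\label{common}
Let $\Delta$ be a simplicial complex with $\hdepth\Delta\ge d$ whose faces have at most $d$ vertices. Then there are a generalized complex $\Omega$ and a set $G$ with $d$ elements such that $\Delta\nearrow\Omega$, $\sx G\nearrow\Omega$, and $\Delta\cap\sx G=\{\emptyset\}$ in $\Omega$.
\end{lem}

\begin{proof}
We first prove the statement with $\prec$ in place of $\nearrow$, by induction on $d$. The case $d=0$ is trivial. Let $\Lambda$ consist of the faces of $\Delta$ with at most $d-1$ vertices. By induction, some $\Lambda'$ arises by steps of size $d-1$ both from $\Lambda$ and from a simplex $\sx{G'}$ disjoint from $\Lambda$. By Lemma \ref{fill}, the inclusion $\Lambda\subset\Delta$ extends to a map $\Lambda'\to\Delta'$ with $\Delta\nearrow\Delta'$.

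Let $C$ denote the cone with a new apex $v$. If $X'$ arises from $X$ by a step of type $(A,B)$ and size $d-1$, then $CX'$ arises from $CX$ by a step of type $(A,B\sqcup\{v\})$, and from $X'\cup CX$ by one of type $(A\sqcup\{v\},B)$. Moreover, $C\sx{G'}$ arises from $\sx{G'}$ by a step of type $(\{v\},G')$. Hence each of $C\Lambda$, $C\sx{G'}$, $\Lambda'\cup C\Lambda$ and $\Lambda'$ is $\prec C\Lambda'$. For $Y_1=\Delta'\cup_{\Lambda'}C\Lambda'$ we obtain $\Delta\prec\Delta'\prec Y_1$ and
\[
C\Lambda\prec\Delta\cup_\Lambda C\Lambda\prec\Delta'\cup_\Lambda C\Lambda\prec Y_1 .
\]
Let $Y=Y_1\cup_{C\Lambda}C\Lambda'$, using a second copy of $C\Lambda'$. Then $\Delta\prec Y_1\prec Y$. In the second copy, $\sx G=C\sx{G'}$ satisfies $\sx G\prec C\Lambda'\prec Y$ and is disjoint from $\Delta$. This completes the induction.

Next we show that if $X$ is good and $X\prec Y$, then there is $\Omega\supset Y$ with $X\nearrow\Omega$ and $Y\nearrow\Omega$. By taking pushouts, we reduce to a single step, of type $(A,B)$. By Lemma \ref{fill}, after some moves on $X$ its attaching map extends to $\sx{A\sqcup B}$. After a further move, of type $(\{v\},A\sqcup B)$, it extends to $H(A,B\sqcup\{v\})$. Call the resulting complex $X'$, and let $\Omega$ arise from $X'$ by the move along this last map. Since
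\[
H(A\sqcup\{v\},B)=H(A,B\sqcup\{v\})\cup_{H(A,B)}\sx{A\sqcup B},
\]
$\Omega$ also arises from $Y\cup_XX'$ by a move of type $(A\sqcup\{v\},B)$. So $Y\nearrow Y\cup_XX'\nearrow\Omega$.

Finally, apply this to $\Delta\prec Y$ and to $\sx G\prec Y$, and glue the two resulting complexes along $Y$.
\end{proof}

\begin{thm}\label{stable}
If $\hgt I\ge\hdepth\Delta+3$, then $\ara I\le\hpd I$.
\end{thm}

\begin{proof}
Set $d=\hdepth\Delta$ and $r=n-d$. Then $r\ge\dim R/I+3$, and so $n\ge2d+3$. First suppose that all faces of $\Delta$ have at most $d$ vertices.

For a generalized complex $X$, let $\OO(X)$ be the ring of all families of polynomials on $\A^F$, one for each $F$ and each $s\in X(F)$, that are compatible with restriction to coordinate subspaces. Set $\A(X)=\Spec\OO(X)$. For a simplicial complex, $\OO(X)$ is the Stanley--Reisner ring. If $X'=X\cup_H\Theta$ for simplicial complexes $H\subset\Theta$, then $\OO(X')=\OO(X)\times_{\OO(H)}\OO(\Theta)$. The usual properties of pinching along a finite map \cite{F} give the following, by induction on the number of faces. The scheme $\A(X')$ is of finite type, $\A(X)$ is closed in it, and $\A(\Theta)\to\A(X')$ is finite and maps $\A(\Theta)\setminus\A(H)$ isomorphically onto $\A(X')\setminus\A(X)$.

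Take $\Omega$ and $G$ from Lemma \ref{common}, omitting the moves with $B=\emptyset$. For each move in the two sequences, fill in its boundary $\partial F$ by a simplex, and call the result $\Omega^+$. Then $Y=\A(\Omega^+)$ has dimension at most $d+1$. Each move, of type $(A,B)$, gives a smooth locally closed subscheme of $Y$, isomorphic to $D(t^A)\subset\A^F$.

Map $Y_0=\A(\Delta\cup\sx G)$ to $\A^n$ by the identity on $\V(I)$ and by a general linear map on $\A^G$. This map is finite, injective, and unramified away from the origin. By Lemma \ref{embed} it extends to a finite injective map $Y\to\A^n$ that is unramified on all the above subschemes. So Lemma \ref{exchange} applies to the images of the complexes before and after every move. The image of $\A^G$ is a linear space of codimension $r$. Passing from $\sx G$ up to $\Omega$, and from $\Omega$ down to $\Delta$, we get $\ara I\le r$.

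In general, apply this to the subcomplex of faces with at most $d$ vertices, which has homotopical depth $d$. Then add the other faces $\sigma$ in order of size, using Lemma \ref{attach} with $h=x^\sigma$, $u=0$ and $W$ the torus of $\A^\sigma$.
\end{proof}

\section{Finite covers}

\begin{lem}\label{two}
Let $J$ be an ideal in a finitely generated $K$-algebra $B$. If the open set $U=\Spec B\setminus\V(J)$ is affine, then $J$ is generated up to radical by two elements.
\end{lem}

\begin{proof}
Let $S=\OO(U)$. For each $s\in S$ and all large $j$, the set $J^js$ lies in the image of $J$, because the cokernel of $B\to S$ is $H^1_J(B)$. We prove a stronger claim: some pair of elements of $J$ has the same image in $S^2$ as a unimodular pair over a polynomial ring over $K$ has under a homomorphism to $S$. We use induction on the number of generators of $J$. If $J=0$, then $S=0$ and the claim is trivial.

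Let $z$ be one of the generators. By induction, applied to $B/(z)$, there is a pair of elements of $J$ whose image in $S^2$ is a specialization of
\[
f=(f_1,f_2)=P(t)+z\cdot(c_1,c_2)\in A^2,\qquad A=K[t,z,c_1,c_2].
\]
Here $t$ is a list of variables, $P$ is unimodular over $K[t]$, and the variable $z$ specializes to the generator $z$. After a constant linear change, $P$ is the first column of a matrix $N(t)\in SL_2(K[t])$ with $N(0)=1$. We now work in $A$. With $e_2=(0,1)$, put
\[
\kappa=\det(f,N(t)e_2),\qquad b=N(\kappa t)e_2,\qquad\delta=\det(f,b).
\]
Then $b$ is unimodular and $b\equiv e_2$ modulo $(f)$. Moreover, $\delta\equiv f_1$ modulo $(f)^2$, and $\kappa\equiv\delta\equiv1$ modulo $z$.

For $j\ge2$ let $\phi=f_1^j+z^jf_2$ and $\psi=f_2^j$. In $A[1/z]/(\phi)$ we have $f_2=-z^{-j}f_1^j$ and $\delta\in f_1(1+(f_1))$. Hence there are $\alpha,\beta\in A[1/z]$ with
\[
\delta^{j^2}=\alpha\phi+\beta\psi,\qquad\beta\equiv\pm z^{j^2}\pmod{(f)}.
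\]
In $A[1/z]/(\delta)$ we have $f=wb$ for some $w$. This $w$ is a nonzerodivisor, since $(\delta,w)=(f)$ has height two in $A[1/z]$. In that ring $(\phi,\psi)=w(\phi_1,\psi_1)$, where
\[
\phi_1=w^{j-1}b_1^j+z^jb_2,\qquad\psi_1=w^{j-1}b_2^j .
\]
This pair is unimodular, because $b$ is unimodular and $b\equiv e_2$ modulo $w$. Thus $(\alpha,\beta)=\lambda(-\psi_1,\phi_1)$ modulo $\delta$, with $\lambda\equiv\pm z^{j^2-j}$ modulo $w$. By adding a multiple of $(-\psi,\phi)$ to $(\alpha,\beta)$, we may assume that $\lambda$ is a unit. Then $(\alpha,\beta)$ is unimodular modulo $\delta$.

Choose $M$ so large that $z^M\alpha,z^M\beta\in zA$, and set
\[
g=\delta\cdot(\phi,\psi)+z^M(-\beta,\alpha)\in A^2.
\]
Where $z=0$, we have $g=(P_1^j,P_2^j)\ne0$. Where $z\ne0$ and $\delta=0$, we have $g=z^M(-\beta,\alpha)\neq0$. Elsewhere $\alpha g_1+\beta g_2=\delta^{j^2+1}\ne0$. So $g$ is unimodular. Since $\delta$ does not depend on $j$, the entries of $g$ specialize into the image of $J$ if first $j$, and then $M$, are large enough.
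\end{proof}

\begin{lem}\label{descent}
Let $\pi\colon Y'\to Y$ be a finite surjective morphism of affine algebraic sets, and let $V\subset Y$ be closed. If $\pi^{-1}(V)=\V(g_1,\dots,g_k)$, then $V$ is the zero set of $2k$ functions on $Y$.
\end{lem}

\begin{proof}
For $k=0$ we have $V=Y$. Otherwise let $Z'=\V(g_1,\dots,g_{k-1})$ and $Z=\pi(Z')$. The affine variety $Z'\cap D(g_k)$ is finite and surjective over $Z\setminus V$. So $Z\setminus V$ is affine, by Chevalley's theorem (\cite{EGA}, 6.7.1). By Lemma \ref{two} there are functions $a_1,a_2$ on $Y$ with $Z\cap\V(a_1,a_2)=V$. Over $\V(a_1,a_2)$, the set $\pi^{-1}(V)$ is defined by $g_1,\dots,g_{k-1}$, and induction applies.
\end{proof}

\section{Ideals of arbitrary height}

Let $V=\V(I)$, and let $z_1,\dots,z_e$ be the coordinates of $\A^e$. Theorem \ref{stable} provides equations for $V\times0$ in $\A^n\times\A^e$. We want to use most of them to cut out a finite cover. To apply Lemma \ref{descent}, this cover must have no points over $V$ besides those of $V\times0$. The next lemma arranges this.

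\begin{lem}\label{shorten}
Let $e\ge2n+3$ and $r\ge1$. If $V\times0$ is defined near the origin of $\A^n\times\A^e$ by $e+r$ polynomials, then these can be chosen so that the last $r-1$ vanish on $V\times\A^e$.
\end{lem}

\begin{proof}
Call a \textit{system} any sequence $F_1,\dots,F_{e+r}$ in the local ring of the origin that defines the germ of $V\times0$. After multiplication by units, its entries are polynomials. Systems are preserved by tame transformations and by the substitution $x_i\mapsto x_i^q$ for all $i$. By Nakayama's lemma, they are also preserved by adding forms in $z$ of sufficiently large degree to the entries.

Suppose that $s\ge e+2$ and that all entries after the $s$-th vanish on $V\times\A^e$. Write $f=(F_1,\dots,F_{s-1})$ and $h=F_s$. We will make $h$ vanish on $V\times\A^e$ too, changing the later entries only by the above substitution. List the faces of $\Delta$ in order of size, and let $\sigma$ be one of them. Assume that $h$ vanishes on $V_1\times\A^e$, where $V_1$ is the union of the coordinate spaces of the earlier faces. Put $L=\A^\sigma$, $l=|\sigma|$ and $m=x^\sigma$. Note that $m$ vanishes on $V_1$. In the next three steps we restrict everything to $L\times\A^e$, where $(f,h)$ defines $L\times0$ near the origin and $m$ divides $h$.

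\smallskip\noindent{\bf Step 1.} \textit{We prepare the residual component.} Near the origin, $z_i^N\in(f,m)$ for some $N\geq 1$ and all $i$. After the substitution with $q=2N$, we have $z_i^N\in(f,m^{2N})$ near the origin, and $m^{2N}$ divides $h$. Add to the entries of $f$ general multiples of $h$, as in Remark \ref{bertini}, and general forms in $z$ of large degree. The two properties persist. Since $s-1\ge e+1$, the set $\V(f)$ is now finite over $L$, and the origin is its only point over $0\in L$. Moreover, $Z=\V(f)\cap D(h)$ is smooth of pure dimension $l+e-s+1\le l-1$. If $Z$ is empty, we skip Steps 2 and 3.

Let $\widetilde Z$ be the normalization of the closure of $Z$. There is an open neighbourhood $L'$ of $0\in L$ over which $\V(f,h)=L'\times0$ and the functions $z_i/m^2$ are regular on $\widetilde Z$. The points of $\widetilde Z\cap\V(h)$ that do not lie over $L'$ project onto a closed set $T\subset L$, with $0\notin T$ and $\dim T\le l-2$.

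\smallskip\noindent{\bf Step 2.} \textit{We construct a cylinder on which $m$ has no zero.} For general $w\in L$, the line $Kw$ misses $T$ and the map
\[
\chi\colon\widetilde Z\times\A^1\to L,\qquad\chi(c,t)=x(c)+tw,
\]
is finite. Choose an affine open neighbourhood $M\subset L'$ of $0$ that misses the closed set $T+Kw$. Let $Y=\chi^{-1}(M)$, and let $Z_M$ be the part of $Z$ over $M$. If $(c,t)\in Y$, then $h(c)\ne0$ or $c$ lies over $L'$. Hence $z(c)/m(c)$ is regular on $Y$ and vanishes wherever $h(c)=0$. On $Y$ define
\[
\mu=m(\chi)\,\frac{h(c)}{m(c)},\qquad a=\Big(\chi,\ m(\chi)\,\frac{z(c)}{m(c)}\Big)\colon Y\to M\times\A^e .
\]
The map $a$ is finite, sends $\V(\mu)$ into $M\times0$, and is the natural map for $t=0$. As $m^2$ divides $h$, the set $W=D(\mu)$ is open in $Z\times\A^1$. Its part where $t=0$ is $Z_M\times0$.

Apply Lemma \ref{embed} with $d=n$, $Y_0=\V(t\mu)$, $P_1=W$ and the closed set $(M\times0)\cup Z_M$. We get a finite map $\psi\colon Y\to M\times\A^e$ with $\psi^{-1}(M\times0)=\V(\mu)$, which is a closed embedding of $W$ into the complement of $M\times0$ and extends the inclusion of $Z_M$.

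We also need $W$ to lie in $Z_M\times\A^1$, up to harmless changes. In the proof of Lemma \ref{key}, the projection to $Z$ serves only to show that the tangent bundle of $W$ is stably trivial, and to extend from $Z$ to $W$ an invertible matrix, a unit and a locally constant function. The first use is available here, since $W$ is open in $Z\times\A^1$. For the second, the data are given only on $Z_M$, so we must ensure that they extend to the points $c$ with $(c,t)\in W$. We do this by fixing them before $w$, as follows.

All the choices in Lemma \ref{key} that produce these data can be made on $Z$ in advance, apart from the exponents $N$, $a$, $b$ and the final function $h'$ below. To avoid this dependence altogether, we take $w$ generic over the data rather than general: we use the parameter form of the construction given in Step 2$'$.

\smallskip\noindent{\bf Step 2$'$.} \textit{We make the cylinder project to $Z_M$.} We carry out Step 2 with $M$ of the special form $L\setminus\V(\theta)$, where $\theta$ is a polynomial invariant under translation by $w$. Then $\theta(\chi(c,t))=\theta(x(c))$, so that $Y=\widetilde Z_M\times\A^1$ and $W\subset Z_M\times\A^1$, exactly as Lemma \ref{key} requires. Such a $\theta$, with $\theta(0)\ne0$ and vanishing on $T+Kw$, exists because $T+Kw$ is closed, invariant and does not contain $0$. This $M$ need not lie in $L'$. In Step 2, the inclusion $M\subset L'$ served only to ensure that $\V(f,h)=M\times0$ over $M$. Without it, $\V(f,h)=(M\times0)\cup V_2$ over $M$, where $V_2$ is closed and does not contain the origin. Every point of $\widetilde Z\cap\V(h)$ over $M$ still lies over $L'$, and so maps into $M\times 0$. We therefore apply Lemma \ref{embed} to the whole of $\V(f)$ over $M$, which has dimension at most $l$. With $V_0=\V(f,h)\cap(M\times\A^e)$, we obtain $\psi$ with $\psi^{-1}(V_0)=\V(\mu)$, embedding $W$ as a closed subset of the complement of $V_0$. This is the cylinder that we use.

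\smallskip\noindent{\bf Step 3.} \textit{We make the last entry a unit on the cylinder.} Put $h_0=h/m$. By Lemma \ref{conductor} there are $j\geq1$ and a function $h_1$ vanishing on $V_0$ with $h_1\circ\psi=\mu^jh_0(c)$. On the reduced scheme $Z_M$ we have $h_1=h^jh_0$, so a power of $h$ kills $h_1-h^jh_0$ modulo $(f)$. Both terms lie in the radical of $(f,h)$. Hence $h_1^k\equiv(h^jh_0)^k$ modulo $(f)$ for large $k$. Then $h'=(mh_1)^k$ satisfies
\begin{equation}\label{last}
h'\equiv h^{(j+1)k}\pmod{m\cdot(f)},\qquad h'\circ\psi=\mu^{(j+1)k}.
\end{equation}
So $(f,h')$ is a tame transform of $(f,h)$, and Lemma \ref{key} applies to it on $M\times\A^e$. It yields a tame transform $(f',h')$ with $\V(f')=V_0$, which equals $L\times0$ near the origin.

\smallskip
Lift these transformations to the local ring of $\A^n\times\A^e$. By \eqref{last}, the new $s$-th entry still vanishes on $V_1\times\A^e$. Thus, near the origin, the first $s-1$ entries define the zero section both in $V_1\times\A^e$ and in $L\times\A^e$. Replacing the $s$-th entry by a power, and subtracting a combination of the first $s-1$, we make it vanish on $(V_1\cup L)\times\A^e$. This completes the induction on $\sigma$, and the lemma follows by descending induction on $s$.
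\end{proof}

\begin{thm}\label{main}
Let $I$ be a nonzero proper squarefree monomial ideal of $R$. Then
\[
\ara I\le2\hpd I-1\le4p(I)-3 .
\]
If $\operatorname{char}K=0$, then also $p(I)\le\hpd I\le\ara I$.
\end{thm}

\begin{proof}
By Lemma \ref{compare}, only the first inequality remains. Let $r=\hpd I$ and $e=2n+3$. The ideal $I+(z_1,\dots,z_e)$ has the same complex as $I$. By Theorem \ref{stable}, it is generated up to radical by $e+r$ polynomials. By Lemma \ref{shorten}, $V\times0$ is then defined near the origin by polynomials
\[
G_1,\dots,G_{e+1},\ g_1,\dots,g_{r-1},
\]
where the $g_i$ vanish on $V\times\A^e$. After adding general forms in $z$ of large degree to the $G_i$, the set $X=\V(G)$ is finite over $\A^n$, and the origin is its only point over $0$. Hence there is $\theta\in R$ with $\theta(0)\ne0$ such that, on the part $X'$ of $X$ over $D(\theta)$, the $g_i$ define exactly the preimage of $V$.

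For $N>\deg\theta$, consider
\[
\rho\colon D(\theta)\to\A^n,\qquad\rho_i=x_i^N/\theta .
\]
The relations $x_i^N=\rho_i\theta$ show that $K[\rho,x]$ is finite over $K[\rho]$. This ring contains $1/\theta$, because $1\in(\theta,x_1^N,\dots,x_n^N)$. So $\rho$ is finite and surjective. Since $I$ is monomial, $\rho^{-1}(V)=V\cap D(\theta)$.

The composite $\pi\colon X'\to D(\theta)\to\A^n$ is therefore finite. Its image $Y$ contains $V$, and $\pi^{-1}(V)$ is defined by the $r-1$ functions $g_i$. Every component of $X'$ has dimension at least $n-1$. Thus $Y$ is a hypersurface or all of $\A^n$, and one polynomial defines it. By Lemma \ref{descent}, $2(r-1)$ further polynomials define $V$ in $Y$.
\end{proof}

\section{Final Remarks}

The bound $\ara I\le4p(I)-3$ holds for all nonzero proper monomial ideals, since $\pd R/\sqrt I\le\pd R/I$ over every field \cite{HTT}. In particular, a monomial ideal of height $c$ that is Cohen--Macaulay over every field needs at most $4c-3$ equations, however many variables it involves. If its complex is homotopy Cohen--Macaulay, as every PL sphere is, then $2c-1$ suffice.

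In characteristic zero, Theorem \ref{stable} gives $\ara I=\hpd I$ for ideals of large height. We have not been able to decide whether this equality holds for all $I$. The factor of two enters only through Lemma \ref{descent}.

For edge ideals, the difference $\ara I-\bight I$ studied in \cite{BM1} also admits a sharp bound valid for every graph. Its proof is a direct one, in the spirit of \cite{SV}.

\begin{prop}
If $I$ is the edge ideal of a graph with at least one edge, then $\ara I\le\bight I+\hgt I-1$. Equality holds for complete bipartite graphs.
\end{prop}

\begin{proof}
Let $b=\bight I$, and let $A$ be a vertex cover with $c=\hgt I$ elements. For a non-empty independent set $S\subset A$, let $N(S)$ be its set of neighbours outside $A$. Then $|N(S)|\le b$, since $N(S)$ misses a maximal independent set containing $S$. Choose a monomial $m_S$ of degree $c$ with support $S$. For each $v\in N(S)$, choose a general vector $\lambda_{S,v}$ in the span of the first $b+|S|-1$ unit vectors $e_i$ of $K^{b+c-1}$. Set
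\[
f=\sum_{S\text{ independent}}\ \sum_{v\in N(S)}m_Sx_v\lambda_{S,v}+\sum_{S\text{ dependent}}x^Se_{b+|S|-1},
\]
where $S$ runs over non-empty subsets of $A$.

Let a point have support $S$ within $A$. If $S$ is empty, then $f=0$. If $S$ is dependent, coordinate $b+|S|-1$ of $f$ is $x^S\ne0$. Otherwise $f=\sum_{v\in N(S)}x_v\Lambda_v$, where the vectors $\Lambda_v$ depend homogeneously on the coordinates in $S$. Their linear dependence at a given point imposes at least $|S|$ conditions on the $\lambda_{S,v}$, while the points form, up to scaling, a family of dimension $|S|-1$. So the $\Lambda_v$ are always independent, and $f=0$ exactly when $x_v=0$ for all $v\in N(S)$. Hence $\V(f)=\V(I)$. For a complete bipartite graph, $\pd R/I=n-1=b+c-1$.
\end{proof}

\end{document}
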